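\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cH}{\mathcal{H}}

\title{Sharp and Effective Finiteness Theorems\\ for Gromov-Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Besson, Courtois, Gallot and Sambusetti proved that only finitely many torsion-free groups act properly on a $\delta$-hyperbolic space of entropy at most $H$ with a quotient of diameter at most $D$. Their bound is not explicit. We show that the number of these groups is at most $\exp\exp\big(C(1+H(\delta+D))\big)$ for a numerical constant $C$, and that this is optimal up to the value of $C$. We also obtain explicit bounds for the number of $\delta$-hyperbolic marked groups of bounded entropy, with or without torsion, and an optimal lower bound for asymptotic displacements in the torsion-free case. The structure theory of approximate groups is replaced by a count of conjugates.
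\end{abstract}

\tableofcontents

\section{Introduction and definitions}

Once a class of spaces is known to contain finitely many topological types, as in Cheeger's theorem \cite{Ch}, one may ask how many. For hyperbolic manifolds of a fixed dimension $n\ge4$, Burger, Gelander, Lubotzky and Mozes \cite{BGLM} answered this question in terms of the volume. Young \cite{Y} then showed, for each $n\ge3$, that the number of closed hyperbolic $n$-manifolds of diameter at most $D$ is doubly exponential in $D$. This article proves that the same law holds, with no reference to a dimension, when curvature bounds are replaced by Gromov-hyperbolicity and a bound on the entropy.

A metric space is called \emph{$\delta$-hyperbolic} if it is proper and geodesic and its geodesic triangles are $\delta$-thin: two points with the same image in the comparison tripod are at distance at most $\delta$.

\begin{defi}
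Let $\delta,H,D>0$. A \emph{$(\delta,H,D)$-action} of a group $\Gamma$ is a proper isometric action on a $\delta$-hyperbolic space $(X,d)$ such that $\diam(\Gamma\backslash X)\le D$ and
$$\Ent(X,d):=\liminf_{R\to+\infty}\frac1R\ln\#\{g\in\Gamma: d(x,gx)\le R\}\le H .$$
We write $\cH(\delta,H,D)$ for the set of isomorphism classes of torsion-free groups admitting such an action.
\end{defi}

A \emph{marked group} $(\Gamma,\Sigma)$ is a group with a finite symmetric generating set. Its hyperbolicity and its entropy are those of its Cayley graph, for which one can take $D=1$. Marked groups are counted up to isomorphisms matching the generating sets. Our starting point is the following result of G.~Besson, G.~Courtois, S.~Gallot and A.~Sambusetti.

\begin{theorem}[\cite{BCGS2}, Theorems 1.4 and 1.6]\label{source}
The set $\cH(\delta,H,D)$ is finite. So is the set of non-cyclic torsion-free $\delta$-hyperbolic marked groups of entropy at most $H$.
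\end{theorem}

The bounds of \cite{BCGS2} are expressed through a function coming from the theorem of Breuillard, Green and Tao on approximate groups \cite{BGT}, whose proof uses ultraproducts and gives no value for it. Explicit bounds have been obtained for particular families: groups with acylindrical splittings, by Cerocchi and Sambusetti \cite{CS}, and small cancellation groups, by Legaspi and Steenbock \cite{LS}. The latter authors record as unknown whether the number in Theorem \ref{source} can be made explicit. We make it explicit, and we determine the order of magnitude of $\ln\ln\#\cH(\delta,H,D)$. In all our statements
$$h:=1+H(\delta+D),\qquad C:=10^{10}.$$
The value of $C$ has not been optimised. The \emph{size} of a presentation is the number of generators plus the total length of the relators.

\begin{theorem}\label{main}
\begin{itemize}
\item[(i)] For all $\delta,H,D>0$, each group in $\cH(\delta,H,D)$ has a presentation of size at most $e^{Ch}$, and
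$$\#\cH(\delta,H,D)\le\exp\exp(Ch).$$
\item[(ii)] There are universal constants $c,C_0>0$ such that, whenever $H\delta\ge C_0$ and $HD\ge C_0$,
$$\#\cH(\delta,H,D)\ge\exp\exp(ch).$$
\end{itemize}
\end{theorem}

For marked groups we obtain the following.

\begin{theorem}\label{marked}
Let $\delta,H>0$ and $D=1$. A non-cyclic torsion-free $\delta$-hyperbolic marked group $(\Gamma,\Sigma)$ of entropy at most $H$ satisfies $\#\Sigma\le\exp\big(C(1+H\delta)h\big)$, and there are at most
$$\exp\exp\big(C(1+H\delta)h\big)$$
such marked groups. Their underlying groups form at most $\exp\exp(Ch)$ isomorphism classes, and at least $\exp\exp(ch)$ classes if $\delta\ge C_0$ and $H\ge\ln3$.
\end{theorem}

Finiteness fails if arbitrary torsion is allowed (\cite{BCGS2}, Section 6). The next theorem shows quantitatively that a large finite subgroup is the only possible cause of failure.

\begin{theorem}\label{torsion}
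Put $\nu:=\exp\exp\exp(Ch)$. For every $(\delta,H,D)$-action of a non virtually cyclic group $\Gamma$ and every $x\in X$, the set $\{g: d(x,gx)\le100(\delta+D)\}$ is covered by at most $\nu$ left cosets of a finite subgroup of $\Gamma$.

Consequently, there are at most $\exp\big((m\nu)^3\big)$ such groups whose finite subgroups have order at most $m$. With $D=1$, the same bound holds for the number of non virtually cyclic $\delta$-hyperbolic marked groups of entropy at most $H$ whose finite subgroups have order at most $m$.
\end{theorem}

Finiteness under a bound on torsion could also be extracted from the method of \cite{BCGS2}; what is new here is the explicit bound. We do not claim that $\nu$ is optimal. Nor do we know whether the factor $1+H\delta$ is needed in Theorem \ref{marked}: our count is sharp for groups, but leaves this gap for their markings.

As in \cite{BCGS2}, the central step is a lower bound for the \emph{asymptotic displacement} $\ell(g):=\lim_k\frac1k d(x,g^kx)$. A non-explicit one is Theorem 1.7 of that article.

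\begin{theorem}\label{displacement}
For every $(\delta,H,D)$-action of a non virtually cyclic group $\Gamma$ and every $a\in\Gamma$ of infinite order, one has $\ell(a)\ge(\delta+D)\exp(-e^{Ch})$. If $\Gamma$ is torsion-free, then $\ell(a)\ge(\delta+D)e^{-Ch}$, and this is optimal up to the value of $C$.
\end{theorem}

Inequalities between the cardinality of a generating set and its entropy were proved by Arzhantseva and Lysenok \cite{AL} and by Delzant and Steenbock \cite{DS}. They apply to all generating sets of a given hyperbolic group, which ours do not. On the other hand, their constants depend on the cardinality of a ball or on acylindricity parameters, which are the quantities that we have to bound.

The proofs keep one ingredient of \cite{BCGS2}, the Bishop--Gromov inequality of \cite{BCGS1}. In place of \cite{BGT} we use Lemma \ref{key}. It says that the conjugates of the short elements attached to one axis fill a definite proportion of a ball of $\Gamma$, so that few such families can be disjoint. This adapts the count of conjugates of abelian subgroups which has been used in finite group theory since Jordan and Frobenius. It yields Theorem \ref{displacement}, and then a bound for the cardinality of balls. That bound is too large to give Theorem \ref{main} directly. We therefore build a presentation along a chain of approximate stabilisers, on the model of the Schreier--Sims method for permutation groups \cite{Si}.

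Section \ref{sec:criteria} gives two counting criteria and Section \ref{sec:displacement} bounds the displacements. The upper bounds for groups are proved in Section \ref{sec:groups} and applied to spaces in Section \ref{sec:spaces}. Section \ref{sec:examples} proves the optimality statements. Standard facts are collected in Section \ref{sec:appendix}.

\begin{notation}\label{notation}
In Sections \ref{sec:criteria} to \ref{sec:groups} and in Section \ref{sec:appendix}, $\Gamma$ is a non virtually cyclic group with a $(\delta,H,D)$-action on $X$. We rescale the metric, which changes neither $h$ nor $H\delta$, so that
$$\delta+D=\tfrac1{100},\qquad\text{and we put}\qquad K:=\lfloor e^{700h}\rfloor .$$
Closed balls are written $\overline B(x,r)$ and Gromov products $(y,z)_x$. The space $X^k$ carries the diagonal action and the maximum of the distances between coordinates, again written $d$. For $\sigma\in X^k$ we set
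$$|g|_\sigma:=d(\sigma,g\sigma),\qquad\Sigma_r(\sigma):=\{g\in\Gamma:|g|_\sigma\le r\}.$$
These sets are finite, symmetric and contain $1$, and $\Sigma_r(\sigma)\Sigma_{r'}(\sigma)\subset\Sigma_{r+r'}(\sigma)$.
\end{notation}

\section{Counting groups through their presentations}\label{sec:criteria}

\emph{We turn the entropy bound into a covering property, then give two ways of describing $\Gamma$ by a bounded amount of data.}

\subsection{Covering balls}

\begin{theorem}[\cite{BCGS1}, Theorem 5.1; see also \cite{BCGS2}, Theorem 3.1]\label{BG}
For $x\in X$ let $v(r):=\#\{g\in\Gamma:d(x,gx)<r\}$. If $R>r\ge10(\delta+D)$, then
$$\frac{v(R)}{v(r)}<3\Big(\frac Rr\Big)^{25/4}e^{6H(R-\frac45r)} .$$
\end{theorem}

\begin{lemma}\label{cover}
Let $R\ge1$ be an integer and $\sigma\in X^k$.
\begin{itemize}
\item[(i)] A closed ball of radius $R$ in $X^k$ is a union of at most $K^{kR}$ sets of diameter at most $1$.
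\item[(ii)] If $S\subset\Gamma$ and $S\sigma$ lies in such a ball, then $S$ has a partition into at most $K^{kR}$ sets $T$ with $T^{-1}T\subset\Sigma_1(\sigma)$.
\item[(iii)] $\Sigma_R(\sigma)$ is covered by at most $K^{kR}$ sets $t\Sigma_1(\sigma)$ with $t\in\Sigma_R(\sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a maximal subset of $\Gamma x\cap\overline B(x,R+D)$ with mutual distances at least $1/5$. The open balls of radius $1/10$ around its points are disjoint and lie in the open ball of radius $1.11R$ around $x$. By Theorem \ref{BG}, and since $H=100(h-1)$, it has at most
$$3(11.1R)^{25/4}e^{666(h-1)R}\le e^{666hR}\le K^R$$
points. Every point of $\overline B(x,R)$ is within $D+1/5<1/2$ of one of them. This proves (i) for $k=1$, and the general case follows by taking products. Assertion (ii) follows from (i), and (iii) from (ii).
\end{proof}

\subsection{Multiplication tables}

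\begin{lemma}\label{tables}
Let $\beta\ge3$. The groups $\Gamma$ as in Notation \ref{notation} with $\#\Sigma_1(x)\le\beta$ for some $x$ form at most $\exp(\beta^3)$ isomorphism classes. The same bound holds for marked groups, when $X$ is the rescaled Cayley graph and $x$ is the identity vertex.
\end{lemma}

\begin{proof}
By Lemma \ref{rips}, $\Gamma$ is determined by the partial multiplication table of $\Sigma_1(x)$. In the marked case, $\Sigma$ is a subset of $\Sigma_1(x)$. There are at most $\sum_{1\le b\le\beta}(b+1)^{b^2}2^b\le\exp(\beta^3)$ possibilities.
\end{proof}

\subsection{Short presentations}

\begin{prop}\label{short}
Let $1\le n\le K$ and let $\tau_0=(o,o,o),\tau_1,\dots,\tau_n$ be points of $X^3$ with $d(\tau_i,\tau_{i+1})\le1$ and $\Sigma_5(\tau_n)=\{1\}$. Then $\Gamma$ has a presentation of size at most $K^{66}$.
\end{prop}

We need two lemmas. The first is a local version, in the spirit of \cite{BS}, of the fact that a finite group $F$ is generated by $\log_2\#F$ elements. Call a set $Y\subset\Sigma_5(\sigma)$ \emph{closed} if $1\in Y=Y^{-1}$ and $YY\cap\Sigma_5(\sigma)\subset Y$.

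\begin{lemma}\label{generation}
For $\sigma\in X^k$ there is $Z\subset\Sigma_4(\sigma)$ with $\#Z\le2K^{5k}\big(1+\log_2\#\Sigma_1(\sigma)\big)$ such that every closed set containing $Z$ contains $\Sigma_4(\sigma)$.
\end{lemma}

\begin{proof}
Let $Y_0=\{1\}$. As long as possible, choose $z_j\in\Sigma_4(\sigma)\setminus Y_{j-1}$ and let $Y_j$ be the smallest closed set containing $z_1,\dots,z_j$. Put $V_j=Y_j\cap\Sigma_1(\sigma)$ and $q=2K^{5k}$. It suffices to prove that $\#V_{p+q}\ge2\#V_p$ whenever $z_{p+q}$ is defined.

For $p<j\le p+q$ we have $z_jV_p\subset Y_j$. These $q$ sets are disjoint: if $z_iv=z_jv'$ with $i<j$ and $v,v'\in V_p$, then $z_j=(z_iv)v'^{-1}\in Y_{j-1}$, which is false. So $\#Y_{p+q}\ge q\,\#V_p$. By Lemma \ref{cover} (ii), some $T\subset Y_{p+q}$ with $\#T\ge2\#V_p$ satisfies $T^{-1}T\subset\Sigma_1(\sigma)$. As $Y_{p+q}$ is closed, $T^{-1}T\subset V_{p+q}$.
\end{proof}

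Let $\pi:G\to\Gamma$ be a homomorphism. A \emph{local section over $\Sigma_r(\tau)$} is a map $s:\Sigma_r(\tau)\to G$ such that $\pi(s(g))=g$, and $s(g)s(g')=s(gg')$ whenever $g,g',gg'\in\Sigma_r(\tau)$. Such a map satisfies $s(1)=1$ and $s(g^{-1})=s(g)^{-1}$.

\begin{lemma}\label{extension}
Let $\tau\in X^3$ satisfy $\#\Sigma_1(\tau)\le K^{9K}$, and let $s$ be a local section of $\pi:G\to\Gamma$ over $\Sigma_5(\tau)$. By adding to $G$ at most $K^{21}$ generators and $2K^{63}$ relators, one obtains a homomorphism $\pi':G'\to\Gamma$, compatible with $\pi$, with a local section $s'$ over $\Sigma_7(\tau)$. Moreover:
\begin{itemize}
\item the new generators are mapped into $\Sigma_7(\tau)$;
\item each new relator is a product of at most three new generators and two values of $s$, or their inverses;
\item each value of $s'$ is the product of a new generator and a value of $s$.
\end{itemize}
\end{lemma}

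\begin{proof}
Write $\Sigma_r=\Sigma_r(\tau)$. Choose $T\subset\Sigma_7$ with $\#T\le K^{21}$ and $\Sigma_7\subset T\Sigma_1$. For each $t\in T$ add a generator $\hat t$, and set $\pi'(\hat t)=t$. We impose two families of relations, whose images hold in $\Gamma$.

First, for $t\in T$ consider $(\tau,t\tau)\in X^6$. The set $\Sigma_r(\tau,t\tau)$ consists of the $w$ such that both $w$ and $t^{-1}wt$ lie in $\Sigma_r$. Lemma \ref{generation} gives a set $Z_t\subset\Sigma_4(\tau,t\tau)$ with at most $K^{32}$ elements. For $w\in Z_t$ we impose
\begin{equation}\label{conj}
s(w)\,\hat t=\hat t\,s(t^{-1}wt).
\end{equation}
The $w\in\Sigma_5(\tau,t\tau)$ for which \eqref{conj} holds in $G'$ form a closed set. Hence \eqref{conj} holds for all $w\in\Sigma_4(\tau,t\tau)$.

Secondly, for each $(t,t',t'')\in T^3$ such that the equation $tut'=t''v$ has a solution $(u,v)\in\Sigma_1\times\Sigma_2$, we choose one solution $(u_0,v_0)$ and impose
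\begin{equation}\label{mult}
\hat t\,s(u_0)\,\hat t'=\hat t''\,s(v_0).
\end{equation}
In all there are at most $K^{53}+K^{63}$ relations.

For each $g\in\Sigma_7$ fix a decomposition $g=tu$ with $t\in T$, $u\in\Sigma_1$, and put $s'(g)=\hat t\,s(u)$. Let $g=tu$, $g'=t'u'$ and $gg'=t''u''$ be three of these decompositions. Then $tut'=t''v$ with $v=u''u'^{-1}\in\Sigma_2$. Put $w=u_0^{-1}u\in\Sigma_2$. Since $t'^{-1}wt'=v_0^{-1}v\in\Sigma_4$, relations \eqref{conj} and \eqref{mult} give
\begin{align*}
s'(g)s'(g')&=\hat t\,s(u_0)s(w)\,\hat t'\,s(u')=\hat t\,s(u_0)\,\hat t'\,s(v_0^{-1}v)s(u')\\
&=\hat t''s(v_0)s(v_0^{-1}v)s(u')=\hat t''s(u'')=s'(gg').\qedhere
\end{align*}
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{short}]
We have $\Sigma_r(\tau_i)\subset\Sigma_{r+2}(\tau_{i+1})$. By Lemma \ref{cover} (iii), $\#\Sigma_1(\tau_i)\le K^9\#\Sigma_1(\tau_{i+1})$, so $\#\Sigma_1(\tau_i)\le K^{9n}$ for every $i$.

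The trivial group has a local section over $\Sigma_5(\tau_n)=\{1\}$. For $i=n,\dots,1$, apply Lemma \ref{extension} at $\tau_i$ and restrict the new section to $\Sigma_5(\tau_{i-1})\subset\Sigma_7(\tau_i)$. We obtain $\pi:G\to\Gamma$, where $G$ has at most $nK^{21}$ generators and at most $2nK^{63}$ relators, each of length at most $2n+3$. We also obtain a local section $s$ over $\Sigma_5(o)$ whose values are words of length at most $n$. By Lemma \ref{rips}, $s$ extends to a homomorphism $s:\Gamma\to G$ with $\pi\circ s=\mathrm{id}$.

For each generator $\hat t$ of $G$, the element $t=\pi(\hat t)$ satisfies $d(o,to)\le2n+7$. Cutting a geodesic $[o,to]$ into pieces of length at most $1$, we write $t$ as a product of at most $2n+7$ elements of $\Sigma_5(o)$. Add the relation $\hat t=s(t)$, which has length at most $1+n(2n+7)$. The map $\pi$ factors through the resulting group, and $s$ becomes surjective, hence an isomorphism. The size of the presentation is at most
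$$2nK^{63}(2n+3)+nK^{21}\big(2+n(2n+7)\big)\le K^{66}.\qedhere$$
\end{proof}

\section{Explicit lower bounds for the asymptotic displacement}\label{sec:displacement}

\emph{If $\ell(a)$ is very small, many configurations of points are almost fixed by a nontrivial power of $a$. We show that an orbit of $\Gamma$ has room for few essentially different such configurations.}

\medskip
The inequalities of Theorem \ref{displacement} follow from the next statement by undoing the rescaling.

\begin{theorem}\label{disp}
Let $a\in\Gamma$ have infinite order. Then
\begin{itemize}
\item[(i)] $\ell(a)\ge\exp(-K^6)$;
\item[(ii)] $\ell(a)\ge K^{-313}$ if $\Gamma$ is torsion-free.
\end{itemize}
\end{theorem}

Let $E$ be the subgroup fixing both $a^+$ and $a^-$, and let $\chi:E\to\Z$ be as in Lemma \ref{axis}. Fix a geodesic line $c$ from $a^-$ to $a^+$, and put $x=c(0)$. By Lemma \ref{axis} (iii),
\begin{equation}\label{manypowers}
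\Sigma_1(x)\ \text{contains at least}\ \frac1{2\ell(a)}\ \text{distinct powers of}\ a .
\end{equation}

\subsection{The main tool}

\begin{defi}
A point $\sigma\in X^k$ is \emph{thin} if $|e|_\sigma\le1$ for some $e\in E$ of infinite order. Two points $\sigma,\sigma'\in X^k$ are \emph{$E$-separated} if $d(e\sigma,\sigma')>2$ for all $e\in E$.
\end{defi}

\begin{lemma}\label{key}
A $\Gamma$-orbit in $X^k$ contains at most $2K^{5k}$ pairwise $E$-separated thin points.
\end{lemma}

\begin{proof}
Let $\sigma_i=g_i\sigma$, for $1\le i\le n$, be such points. Choose $e_i\in E\cap\Sigma_1(\sigma_i)$ with $\chi(e_i)>0$, and put
$$V_i=E\cap\Sigma_2(\sigma_i),\qquad V_i^+=\{fe_i:f\in V_i,\ \chi(f)\ge0\}\subset\Sigma_3(\sigma_i).$$
As $V_i$ is symmetric, $\#V_i^+\ge\frac12\#V_i$. Every element of $V_i^+$ has $a^+$ as its attracting point and $a^-$ as its repelling point. Consider the maps
$$\Phi_i:\Sigma_1(\sigma)\times V_i^+\to\Sigma_5(\sigma),\qquad\Phi_i(p,e)=(g_ip)^{-1}e\,(g_ip).$$
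Suppose that $\Phi_i(p,e)=\Phi_j(p',e')$. Then $f=g_jp'p^{-1}g_i^{-1}$ satisfies $fef^{-1}=e'$, so $f\in E$. Moreover $d(f\sigma_i,\sigma_j)=|p'p^{-1}|_\sigma\le2$. Hence $i=j$ and $f\in V_i$.

Thus the images of the $\Phi_i$ are disjoint. Since $(p,e)$ and $f$ determine $(p',e')$, the fibres of $\Phi_i$ have at most $\#V_i$ elements, so each image has at least $\frac12\#\Sigma_1(\sigma)$ elements. We conclude because $\#\Sigma_5(\sigma)\le K^{5k}\#\Sigma_1(\sigma)$.
\end{proof}

Taking a maximal $E$-separated subfamily, we deduce:

\begin{corollary}\label{cluster}
Among $M\ge1$ thin points of one $\Gamma$-orbit in $X^k$ there is a point $\omega$ such that at least $M/(2K^{5k})$ of them lie within distance $2$ of $E\omega$.
\end{corollary}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{disp} (i)]
The function $\rho(z)=d(z,Ex)$ is $E$-invariant and $1$-Lipschitz. It is unbounded because $E$ has infinite index in $\Gamma$. Put $n=2K^5$ and take $z$ with $\rho(z)>3n$. After translating $z$ by an element of $E$ we have $\rho(z)=d(x,z)$, and then $\rho=d(x,\cdot)$ along $[x,z]$.

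For $0\le j\le n$ choose $z_j\in\Gamma x$ within $D$ of the point of $[x,z]$ at distance $3j$ from $x$. Since $|\rho(z_j)-3j|\le D$, these $n+1$ points are pairwise $E$-separated. By Lemma \ref{key}, some $z_j$ is not thin. The powers of $a$ in \eqref{manypowers} therefore send $z_j$ to points of $\overline B(x,3n+2)$ with mutual distances greater than $1$. Lemma \ref{cover} gives $1/(2\ell(a))\le K^{6K^5+2}$, which implies (i).
\end{proof}

\subsection{The torsion-free case}

Now $E$ is cyclic. The improvement comes from an approximate form of the fact that an abelian group acting transitively on $M$ points has $M$ orbits on ordered pairs.

Put $E_1=E\cap\Sigma_1(x)$ and $N=\#E_1$. For integers $L\ge0$ and $r\ge1$ let
$$\sigma_L=(x,c(L))\in X^2,\qquad\Omega_r(L)=\Sigma_r(x)\,\sigma_L .$$
Let $M(L)$ be the largest cardinality of a subset of $\Omega_1(L)$ with mutual distances greater than $26$. Then $\Omega_1(L)$ is covered by $M(L)$ closed balls of radius $26$, and $\Omega_r(L)$ is covered by $K^r$ translates of $\Omega_1(L)$. By Lemma \ref{cover},
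\begin{equation}\label{omega}
\Omega_r(L)\ \text{is a union of at most}\ K^{r+52}M(L)\ \text{sets of diameter at most}\ 1 .
\end{equation}

\begin{lemma}\label{gap}
If $N>\big(K^{62}M(L)\big)^2$, then $M(L)\le K^{41}$.
\end{lemma}

\begin{proof}
We drop $L$ from the notation. The $N$ images under $E_1$ of a point of $\Omega_9\times\Omega_9$ lie in $\Omega_{10}\times\Omega_{10}$. By \eqref{omega}, two of them are at distance at most $1$. Since $\Gamma$ is torsion-free, all points of $\Omega_9\times\Omega_9\subset X^4$ are thin, and so are all points of $\Omega_9\subset X^2$.

Let $\omega_1,\dots,\omega_M\in\Omega_1$ have mutual distances greater than $26$. Corollary \ref{cluster} gives a point $\omega=g\sigma$ with $g\in\Sigma_1(x)$, a set $I$ of at least $M/(2K^{10})$ indices, and elements $e_i\in E$ with $d(\omega_i,e_i\omega)\le2$ for $i\in I$. As $E$ is abelian,
\begin{equation}\label{abelian}
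d(\omega_i,e\omega_i)\le d(\omega,e\omega)+4\qquad(i\in I,\ e\in E).
\end{equation}
Apply Corollary \ref{cluster} again, to the points $g^{-1}\omega_i\in\Omega_2$ with $i\in I$. We get $\omega'\in\Omega_2$, a set $J\subset I$ with $\#J\ge M/(4K^{20})$, and elements $f_i\in E$ with $d(f_i\omega',g^{-1}\omega_i)\le2$ for $i\in J$. The first coordinates of $\omega'$ and of $g^{-1}\omega_i$ lie in $\overline B(x,2)$, so $d(x,f_ix)\le6$. Thus $\ell(f_i)\le6$, and Lemma \ref{axis} (iii) gives $|f_i|_\sigma\le7$.

The points $\theta_i=(gf_i\sigma,\,gf_i\omega')$, for $i\in J$, belong to one $\Gamma$-orbit and to $\Omega_9\times\Omega_9$, so they are thin. They satisfy
$$d(gf_i\sigma,\omega)\le7,\qquad d(gf_i\omega',\omega_i)\le2 .$$
Suppose that $d(e\theta_i,\theta_j)\le2$ for some $e\in E$. Then $d(e\omega,\omega)\le16$ and $d(e\omega_i,\omega_j)\le6$. By \eqref{abelian}, $d(\omega_i,\omega_j)\le26$, so $i=j$. The $\theta_i$ are therefore pairwise $E$-separated, and Lemma \ref{key} gives $\#J\le2K^{20}$. Hence $M\le8K^{40}\le K^{41}$.
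\end{proof}

\begin{proof}[End of the proof of Theorem \ref{disp}]
Suppose that $N>K^{312}$. We have $M(0)=1$. Since $d(g\sigma_L,g\sigma_{L+1})=1$ for all $g$, \eqref{omega} shows that $\Omega_1(L+1)$ is a union of at most $K^{53}M(L)$ sets of diameter at most $3$. Hence $M(L+1)\le K^{53}M(L)$. If $M(L)\le K^{41}$, then $M(L+1)\le K^{94}$, and Lemma \ref{gap} improves this to $M(L+1)\le K^{41}$. So $M(L)\le K^{41}$ for all $L$.

The set $\Sigma_1(x)$ generates $\Gamma$, so it contains some $t\notin E$. By Lemma \ref{axis} (ii), no nontrivial element of $E$ fixes $ta^+$. The $N$ rays $L\mapsto et\,c(L)$, with $e\in E_1$, thus have distinct endpoints. For large $L$, the points $et\sigma_L\in\Omega_2(L)$ have mutual distances greater than $1$. By \eqref{omega}, $N\le K^{54}M(L)\le K^{95}$, a contradiction.

Therefore $N\le K^{312}$, and \eqref{manypowers} gives $\ell(a)\ge\frac12K^{-312}\ge K^{-313}$.
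\end{proof}

\section{Effective finiteness results for groups}\label{sec:groups}

\emph{An isometry which almost fixes a large tripod has exponentially small asymptotic displacement. Together with Theorem \ref{disp}, this supplies the hypotheses of the criteria of Section \ref{sec:criteria}.}

\subsection{Bounding the number of generators}

By Lemma \ref{rays} we can fix $o\in X$ and geodesic rays $c_1,c_2,c_3$ issuing from $o$ such that
\begin{equation}\label{tripod}
(c_i(t),c_j(t'))_o\le\delta\qquad(i\ne j,\ t,t'\ge0).
\end{equation}
We put $\tau_t=(c_1(t),c_2(t),c_3(t))$. By \eqref{hyp}, for all $z\in X$ and $t\ge0$,
\begin{equation}\label{twolegs}
(z,c_i(t))_o\le2\delta\quad\text{for at least two indices }i .
\end{equation}

\begin{lemma}\label{rigid}
If $t>R+3\delta$ and $|g|_{\tau_t}\le R$, then $d(o,go)\le7\delta$ and $|g|_{\tau_{t-R}}\le25\delta$.
\end{lemma}

\begin{proof}
Put $y_i=c_i(t)$. We have $(y_i,gy_i)_{go}\ge t-R>3\delta$, and $(gy_i,gy_j)_{go}\le\delta$ for $i\ne j$. Using \eqref{hyp} twice, we get $(y_i,y_j)_{go}\le3\delta$. For the two indices $i,j$ given by \eqref{twolegs} with $z=go$, both $d(go,y_i)$ and $d(go,y_j)$ are at least $d(o,go)+t-4\delta$. Hence $(y_i,y_j)_{go}\ge d(o,go)-4\delta$, and $d(o,go)\le7\delta$.

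Now let $i$ be arbitrary, $t'=t-R$ and $u=c_i(t')$. Then $(u,y_i)_o=t'$, $(y_i,gy_i)_o\ge t'$ and $(gy_i,gu)_o\ge t'-7\delta$. So $(u,gu)_o\ge t'-9\delta$. As $d(o,gu)\le t'+7\delta$, we obtain $d(u,gu)\le25\delta$.
\end{proof}

\begin{prop}\label{balls}
Let $\Gamma$ be torsion-free. Put $j=\lceil313\ln K\rceil$ and $L_0=100\delta(j+1)$. Then
\begin{itemize}
\item[(i)] $\Sigma_R(\tau_{R+L_0})=\{1\}$ for every $R>0$;
\item[(ii)] $\#\Sigma_1(x)\le\exp\big(5\cdot10^8(1+H\delta)h\big)$ for every $x\in X$.
\end{itemize}
\end{prop}

\begin{proof}
If $g\in\Sigma_R(\tau_{R+L_0})$, then $|g|_{\tau_{L_0}}\le25\delta$ by Lemma \ref{rigid}. For $t\ge200\delta$ and $f\in\Gamma$, the same lemma shows that
$$|f|_{\tau_t}\le25\delta\ \Longrightarrow\ |f^4|_{\tau_t}\le100\delta\ \Longrightarrow\ |f^4|_{\tau_{t-100\delta}}\le25\delta .$$
Applying this $j$ times gives $4^j\ell(g)\le25\delta$, so $\ell(g)<K^{-313}$. By Theorem \ref{disp} (ii), $g=1$.

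The set $\Sigma_2(o)\tau_{1+L_0}$ lies in the ball of radius $L_0+3$ around $\tau_0$. By (i) and Lemma \ref{cover} (ii), $\#\Sigma_2(o)\le K^{3(L_0+4)}$. Since $100\delta h\le1+H\delta$, we have $L_0\le314\cdot700\,(1+H\delta)$. Finally $x$ is within $D$ of $\Gamma o$, so $\Sigma_1(x)$ is conjugate to a subset of $\Sigma_2(o)$. This proves (ii).
\end{proof}

\subsection{Finiteness for torsion-free groups}

\begin{proof}[Proof of Theorem \ref{main} (i)]
A torsion-free virtually cyclic group is trivial or infinite cyclic, and has a presentation of size at most $1$. For the other groups, put $n=\lceil L_0\rceil+5\le K$. Proposition \ref{balls} (i) gives $\Sigma_5(\tau_n)=\{1\}$, so Proposition \ref{short} provides a presentation of size at most $\Lambda=K^{66}\le e^{Ch}$. Such a presentation is described by its number of generators and a string of $2\Lambda$ symbols, each a letter, an inverse letter, a separator or a blank. Hence
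$$\#\cH(\delta,H,D)\le(\Lambda+1)(2\Lambda+2)^{2\Lambda}\le\exp(K^{67})\le\exp\exp(Ch).\qedhere$$
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{marked}]
In the rescaled Cayley graph, $\Sigma\subset\Sigma_1(x)$ for the identity vertex $x$. Proposition \ref{balls} (ii) bounds $\#\Sigma$, and Lemma \ref{tables} then bounds the number of marked groups. The underlying groups belong to $\cH(\delta,H,1)$.
\end{proof}

\subsection{Finiteness for groups with torsion}

Fix $x\in X$ and put $R=K+2$. For $L\ge0$, let $U_L$ be the symmetric set of the elements of $\Gamma$ which move every point of $\overline B(x,L)$ by at most $1$. We have
\begin{equation}\label{improve}
g\ \text{moves every point of}\ \overline B(x,L+5)\ \text{by at most}\ 3\ \Longrightarrow\ g\in U_L .
\end{equation}
Indeed, for $y\in\overline B(x,L)$ choose $\gamma$ with $d(y,\gamma o)\le D$. Then $|\gamma^{-1}g\gamma|_{\tau_4}\le3$, and Lemma \ref{rigid} gives $d(y,gy)\le7\delta+2D\le1$.

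\begin{prop}\label{finite}
For $L=2K^{13}$, the set $U_L$ generates a finite group.
\end{prop}

The proof rests on two lemmas. The first says that having finite order is stable under small perturbations. The second says that the short elements of $\Gamma$ do not all preserve one direction.

\begin{lemma}\label{perturb}
If $g$ has finite order, $d(x,gx)\le K^2$ and $q\in U_{K^{13}}$, then $gq$ has finite order.
\end{lemma}

\begin{proof}
For $0\le j\le J:=2K^6$ put $g_j=g^{2^j}$ and write $(gq)^{2^j}=g_jq_j$. Then $q_{j+1}=(g_j^{-1}q_jg_j)q_j$. By Lemma \ref{elliptic} (i), $d(x,g_jx)\le K^2+j\le3K^6-5$. If $q_j\in U_L$ with $L\ge3K^6$, then $q_{j+1}$ moves the points of $\overline B(x,L-3K^6+5)$ by at most $2$, so $q_{j+1}\in U_{L-3K^6}$ by \eqref{improve}. As $3K^6J\le K^{13}$, we get $q_J\in U_0$. Thus $2^J\ell(gq)\le d(x,g_Jq_Jx)\le3K^6$, and $\ell(gq)<\exp(-K^6)$. We conclude by Theorem \ref{disp} (i).
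\end{proof}

\begin{lemma}\label{direction}
For every $z\in X$ there is $t\in\Sigma_R(x)$ with $(z,tz)_x\le3R$.
\end{lemma}

\begin{proof}
We first show by induction that the sphere of integer radius $n$ around $x$ contains $2^n$ points with mutual distances greater than $1$. Given such a point $y$, translate the rays $c_i$ so that their origin is within $D$ of $y$. By \eqref{twolegs}, two of them meet the sphere of radius $n+1$ at a parameter in $[1-D,\,1+D+4\delta]$. Call these two points the children of $y$. By \eqref{tripod}, they are at distance at least $2-2D-2\delta>1$. A child $u$ of $y$ satisfies $d(y,u)\le1+2D+4\delta$, hence $(y,u)_x\ge n-D-2\delta$. Suppose that children $u,u'$ of $y,y'$ satisfy $d(u,u')\le1$. Then $(u,u')_x>n$, so $(y,y')_x\ge n-D-4\delta$ by \eqref{hyp}. This gives $d(y,y')<1$, so $y=y'$, and the induction is complete.

Take $n=K$ and, for each of the $2^K$ points $y$, choose $\gamma_y$ with $d(\gamma_yx,y)\le D$. The sets $\gamma_y\Sigma_1(x)$ lie in $\Sigma_R(x)$. If $g\in\gamma_y\Sigma_1(x)$ then $y\in\overline B(gx,2)$, so $g$ belongs to at most $K^2$ of them. Hence
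\begin{equation}\label{growth}
\#\Sigma_R(x)\ge2^KK^{-2}\,\#\Sigma_1(x).
\end{equation}

Suppose that the lemma fails for $z$. Taking $t=1$ gives $d(x,z)>3R$. Let $c$ parametrise $[x,z]$ and put $p=c(2R)$. Let $t\in\Sigma_R(x)$ and $r=d(x,tp)\in[R,3R]$. Since $(tx,tz)_{tp}=0$ and $(x,tx)_{tp}\ge R$, we have $(x,tz)_{tp}\le\delta$, that is, $(tp,tz)_x\ge r-\delta$. Together with $(tz,z)_x>3R$ and $(z,c(r))_x=r$, this gives $(tp,c(r))_x\ge r-3\delta$, so $d(tp,c(r))\le6\delta$.

Cut $[R,3R]$ into $4R$ intervals of length $1/2$. According to the value of $r$, this divides $\Sigma_R(x)$ into at most $4R$ sets $T$ with $T^{-1}T\subset\Sigma_1(p)$. As $\Sigma_1(p)$ is conjugate to a subset of $\Sigma_2(x)$, we get $\#\Sigma_R(x)\le4RK^2\#\Sigma_1(x)$. This contradicts \eqref{growth}.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{finite}]
If $\langle U_L\rangle$ is infinite, its orbits are unbounded. There is then a product $g=q_1\cdots q_k$ of elements of $U_L$ such that $d(x,gx)\ge20R$ and all the products $q_1\cdots q_i$ move $x$ by at most $20R+1$. Lemma \ref{direction} gives $t\in\Sigma_R(x)$ with $(gx,tgx)_x\le3R$. Put $g'=tgt^{-1}=q_1'\cdots q_k'$, where $q_i'=tq_it^{-1}\in U_{L-R}\subset U_{K^{13}}$.

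All initial subproducts of $q_1'\cdots q_k'$ and of $q_1\cdots q_kq_1'\cdots q_k'$ move $x$ by at most $42R+2\le K^2$. By Lemma \ref{perturb} and induction, $g$, $g'$ and $gg'$ have finite order. But $d(x,g'x)\ge18R$, and $(gx,g'x)_x\le4R$ because $d(g'x,tgx)\le R$. This contradicts Lemma \ref{elliptic} (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
Let $L=2K^{13}$. By Lemma \ref{cover} (i) there is a tuple $\sigma$ of $k\le K^{L+5}$ points of $\overline B(x,L+5)$ such that every point of this ball is within $1$ of one of them. By \eqref{improve}, $\Sigma_1(\sigma)\subset U_L$. By Lemma \ref{cover} (ii), $\Sigma_1(x)$ is covered by at most
$$K^{k(L+6)}\le\exp\exp(K^{14})\le\nu$$
left translates of $\Sigma_1(\sigma)$, hence by as many cosets of the finite group $\langle U_L\rangle$. If finite subgroups have order at most $m$, then $\#\Sigma_1(x)\le m\nu$ and Lemma \ref{tables} applies.
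\end{proof}

\section{Effective finiteness results for spaces}\label{sec:spaces}

\emph{The passage from groups to aspherical spaces made in \cite{BCGS2} now gives explicit numbers.}

\begin{corollary}
Consider the compact aspherical ANR length spaces of diameter at most $D$ whose universal cover is $\delta$-hyperbolic and has entropy at most $H$. They form at most $\exp\exp(Ch)$ homotopy types. The closed manifolds of dimension at least $5$ among them form at most $\exp\exp(Ch)$ homeomorphism types.
\end{corollary}

\begin{proof}
The fundamental group of such a space is torsion-free and determines its homotopy type (\cite{BCGS2}, Section 5.2), so Theorem \ref{main} (i) applies. By \cite{BL}, two closed aspherical manifolds of dimension at least $5$ with isomorphic hyperbolic fundamental groups are homeomorphic.
\end{proof}

\section{Examples}\label{sec:examples}

\emph{We prove the lower bounds in Theorems \ref{main} and \ref{marked}, and the optimality in Theorem \ref{displacement}. Metrics are no longer normalised, and $C_1,C_2,\dots$ are universal constants.}

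\subsection{Dependence on the hyperbolicity constant}

\begin{prop}\label{many}
For every large integer $k$ there are at least $\exp\exp(k/2)$ pairwise non-isomorphic, non-cyclic, torsion-free groups generated by two elements for which the Cayley graph is $C_1k$-hyperbolic.
\end{prop}

Small cancellation easily provides many presentations. To distinguish the groups, we include six fixed relators which forbid actions on trees, in the manner of Pride \cite{Pr}. Counting isomorphism types through rigidity is also the strategy of \cite{KS}.

We use the following facts about a finite $C'(1/6)$ presentation without proper powers (see \cite{LyS}, Chapter V, and Strebel's appendix to \cite{GH}). The group is torsion-free. A nonempty reduced word representing $1$ contains more than half of a cyclic conjugate of a relator or of its inverse. The Cayley graph is hyperbolic, with constant at most a universal multiple of the maximal length of a relator.

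\begin{proof}
\emph{The fixed relators.} In the free group on $a,b$, consider the six pairs
$$(u,v)=(a,\,ba^{\pm1}b^{-1}),\quad(b,\,ab^{\pm1}a^{-1}),\quad(ab,\,(ba)^{\pm1}).$$
To each we attach the reduced form $r_j$ of a word $u^{n_1}v^{n_2}\cdots u^{n_{99}}v^{n_{100}}$ with positive exponents. This form is cyclically reduced. It consists of $100$ \emph{stretches}, which are powers of $a$, $b$, $ab$ or $ba$, and consecutive stretches are separated by at most one letter. We choose the exponents so that the $600$ stretches have distinct lengths in $[10^4,2\cdot10^4]$, and so that $n_1-n_2+\dots-n_{100}=1$ for the pairs $(a,ba^{-1}b^{-1})$ and $(b,ab^{-1}a^{-1})$. The group $G=\langle a,b\mid r_1,\dots,r_6\rangle$ is then perfect.

The stretches are exactly the maximal subwords of period $2$ and length at least $10$ of the cyclic words $r_j$. Each uses only positive letters or only negative letters. A subword of length $5\cdot10^4$ contains a stretch with its two neighbouring letters, so it occurs at only one position in the cyclic words $r_j^{\pm1}$. Note that $5\cdot10^4<|r_j|/6$.

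\emph{The variable relators.} Take a binary de Bruijn word of length $2^k$; its subwords of length $k$ are distinct. Cut from it $n=\lfloor2^k/(100k)\rfloor$ disjoint subwords of length $100k$. Replacing the two digits by the blocks $a^3b^4$ and $a^4b^3$ gives positive words $w_1,\dots,w_n$ of length $700k$.

A word of length $7(3k+2)<700k/6$ occurs at most once in the cyclic words $w_i^{\pm1}$. Indeed, the subwords $ba$ mark the block boundaries, so two occurrences in the $w_i$ have $3k$ consecutive blocks in common. Among these, some $k$ consecutive blocks cross the end of the relator in neither occurrence, and they determine the position. Moreover, any $14$ consecutive letters of $w_i$ contain both $a^3$ and $b^3$, whereas no $r_j^{\pm1}$ contains both. So for every $I\subset\{1,\dots,n\}$ the presentation
$$\Gamma_I=\langle a,b\mid r_1,\dots,r_6,\ w_i\ (i\in I)\rangle$$
is $C'(1/6)$ without proper powers. Hence $\Gamma_I$ is torsion-free and its Cayley graph is $C_1k$-hyperbolic. It is nontrivial and perfect, thus non-cyclic. Since $w_i\ne1$ in $\Gamma_I$ for $i\notin I$, the $2^n$ maps $G\to\Gamma_I$ have distinct kernels.

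\emph{Every isometric action of $G$ on an $\R$-tree has a fixed point.} Otherwise, by Serre's lemma, one of $u=a$, $b$, $ab$ is hyperbolic. Let $v=bab^{-1}$, $aba^{-1}$, $ba=b(ab)b^{-1}$ respectively. If $u$ and $v$ have the same axis, then $G$ preserves this line and acts nontrivially on it. This is impossible, because $G$ is perfect and $\mathrm{Isom}(\R)$ is solvable. If the axes differ, then one of the four pairs $(u^{\pm1},v^{\pm1})$ freely generates a free semigroup, by the usual ping-pong argument (see \cite{BdH}). But some $r_j^{\pm1}$ is a nonempty positive word in this pair, a contradiction.

\emph{Isomorphism classes.} We now use the Bestvina--Paulin argument \cite{Be,Pa}. There is $C_2$ such that every isometric action of $G$ on an $\eta$-hyperbolic space, with $\eta>0$, has a point moved by at most $C_2\eta$ by both $a$ and $b$. If not, we could rescale a sequence of counter-examples so that $\inf_y\max\{d(y,ay),d(y,by)\}=1$ and $\eta\to0$. An ultralimit based at almost minimising points would be an $\R$-tree on which $G$ has no fixed point.

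Every homomorphism $G\to\Gamma_I$ is therefore conjugate to one which sends $a$ and $b$ to words of length at most $C_2C_1k+1$. These homomorphisms thus have at most $e^{C_3k}$ different kernels. If $\Gamma_J\simeq\Gamma_I$, the kernel of $G\to\Gamma_J$ is one of them. So there are at least $2^ne^{-C_3k}$ isomorphism classes, which exceeds $\exp\exp(k/2)$ for large $k$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{marked}]
Put $p=\lfloor H/\ln3\rfloor\ge1$. Mark each group of Proposition \ref{many} by its nontrivial elements of length at most $p$. The entropy is at most $p\ln3\le H$. The new word distance is $\lceil d/p\rceil$, where $d$ is the old one. The new Cayley graph therefore satisfies \eqref{hyp} with constant $C_1k/p+O(1)$, and so it is $C_4(k/p+1)$-hyperbolic. For $\delta$ large, take $k=\lfloor p\delta/(2C_4)\rfloor$, which is at least a universal multiple of $h$.
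\end{proof}

\subsection{Dependence on the diameter}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Give length $(\ln3)/H\le D$ to the edges of the Cayley graphs of Proposition \ref{many}, with $k=\lfloor H\delta/(C_1\ln3)\rfloor$. This produces at least $\exp\exp(k/2)$ elements of $\cH(\delta,H,D)$, which is enough when $\delta\ge D$.

When $D\ge\delta$ we use covers of logarithmic diameter, as in \cite{Y}. Let $S$ be a closed hyperbolic surface of genus $2$, and let $Y$ be $S$ with two loops of length $1$ attached at a point $y$. The universal cover of $Y$ is $\mathrm{CAT}(-1)$; let $\delta_0$ and $H_0$ be its hyperbolicity constant and its entropy. The group $\pi_1(S)$ maps onto the free group of rank $2$. For odd $n\ge3$, this free group acts on $\Z/n\Z$ by $i\mapsto i+1$ and $i\mapsto2i$. By binary expansion, the Schreier graph has diameter $O(\ln n)$. The corresponding cover $S_n$ of $S$ has genus $n+1$ and diameter $O(\ln n)$.

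Take the rooted binary tree of depth $k$ with unit edges, and number its leaves from $1$ to $2^k$. Given a set $I$ of odd integers in $[3,2^k]$, attach $S_n$ to the leaf $n$ for each $n\in I$, at a point above $y$. The resulting space $Y_I$ has diameter at most $C_5k$. Send each $S_n$ to $S$, and the two edges descending from each vertex to the two loops. This defines a locally isometric embedding $Y_I\to Y$. It is injective on fundamental groups and lifts to an isometric embedding of universal covers (\cite{BH}, II.4.14). Hence $\pi_1(Y_I)$ has a $(\delta_0,H_0,C_5k)$-action.

These groups are free products of surface groups. They are torsion-free, and pairwise non-isomorphic by uniqueness of the free product decomposition. There are $2^{2^{k-1}-1}$ of them. Multiply the metrics by $H_0/H$ and take $k=\lfloor HD/(C_5H_0)\rfloor$. If $H\delta\ge H_0\delta_0$, all these groups belong to $\cH(\delta,H,D)$.
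\end{proof}

\subsection{Small asymptotic displacements}

Mark the free group on $a,b$ by $\{a^{\pm1},\dots,a^{\pm n},b^{\pm1}\}$. Its Cayley graph consists of copies of the Cayley graph of $(\Z,\{\pm1,\dots,\pm n\})$ joined by separating edges. These copies are hyperbolic uniformly in $n$ (\cite{BCGS2}, Section 6.1), hence so is the whole graph. The entropy is at most $H=\ln(2n+2)$, while $\ell(a)=1/n\le4e^{-H}$. Thus the exponential decay in the torsion-free part of Theorem \ref{displacement} cannot be avoided.

\section{Appendix: facts about Gromov-hyperbolic spaces}\label{sec:appendix}

\emph{The following facts are classical \cite{BH,CDP,GH}. We state them under Notation \ref{notation} and check the constants that we use.}

\medskip
Thinness of triangles gives, for all $w,x,y,z\in X$,
\begin{equation}\label{hyp}
(x,z)_w\ge\min\{(x,y)_w,(y,z)_w\}-\delta .
\end{equation}
Equivalently, $d(x,z)+d(y,w)\le\max\{d(x,y)+d(z,w),\,d(x,w)+d(y,z)\}+2\delta$.

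\begin{lemma}\label{rips}
For $r\ge1$ and $x\in X$, the group $\Gamma$ is presented by the generators $[g]$, $g\in\Sigma_r(x)$, and the relations $[g][g']=[gg']$ for $g,g',gg'\in\Sigma_r(x)$.
\end{lemma}

\begin{proof}
Subdividing geodesics shows that $\Sigma_r(x)$ generates $\Gamma$. A relation corresponds to a cyclic sequence $(\gamma_i)$ with $d(\gamma_ix,\gamma_{i+1}x)\le r$. Let $v=\gamma_ix$ be farthest from $x$. If $d(x,v)\le r/2$, all mutual distances are at most $r$ and the relation follows from the given ones. Otherwise take $v'\in[x,v]$ with $d(v,v')=r/2$. By \eqref{hyp}, $d(\gamma_{i\pm1}x,v')\le r/2+2\delta$. Using two of the given relations, we may replace $\gamma_i$ by an element $\gamma$ with $d(\gamma x,v')\le D$. This decreases $\sum_id(x,\gamma_ix)$ by at least $r/2-D$, so the process ends.
\end{proof}

\begin{lemma}\label{axis}
An element $a\in\Gamma$ of infinite order has exactly two fixed points in $\partial X$, an attracting one $a^+$ and a repelling one $a^-$. Let $E$ be the subgroup fixing both.
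\begin{itemize}
\item[(i)] $\langle a\rangle$ has finite index in $E$. There is a homomorphism $\chi:E\to\Z$ with finite kernel such that $e^\pm=a^\pm$ whenever $\chi(e)>0$.
\item[(ii)] If $\Gamma$ is torsion-free, then $E$ is cyclic and $ta^+\notin\{a^+,a^-\}$ for $t\notin E$.
\item[(iii)] If $y$ lies on a geodesic line from $a^-$ to $a^+$, and $e\in E$ is trivial or has infinite order, then $d(y,ey)\le\ell(e)+\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertions (i) and (ii) are the usual description of elementary subgroups of hyperbolic groups (\cite{GH}, Chapter 8). If $\ell(e)>3\delta$, then $d(y,ey)\le\ell(e)+16\delta$ (\cite{BCGS2}, Lemma 3.6 and the first inequality in the proof of Proposition 3.7). If $0<\ell(e)\le3\delta$, choose $j$ with $3\delta<j\ell(e)\le6\delta$ and write $e=e^{j+1}e^{-j}$. This gives $d(y,ey)\le\ell(e)+44\delta$.
\end{proof}

\begin{lemma}\label{rays}
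There are a point $o$ and three geodesic rays issuing from $o$ which satisfy \eqref{tripod}.
\end{lemma}

\begin{proof}
Since $\Gamma$ is not virtually cyclic, $\partial X$ has at least three points. Take triangles whose vertices tend to three distinct boundary points; the legs of their comparison tripods tend to infinity. A point mapped to the branch point is within $\delta$ of each side, so the geodesics from it to the vertices satisfy \eqref{tripod}. Translate these points into a compact set and pass to a limit.
\end{proof}

\begin{lemma}[cf. \cite{CDP}, Chapter 9]\label{elliptic}
Let $g,g'\in\Gamma$ have finite order and let $x\in X$.
\begin{itemize}
\item[(i)] $d(x,g^2x)\le d(x,gx)+2\delta$.
\item[(ii)] If $\min\{d(x,gx),d(x,g'x)\}\ge2(gx,g'x)_x+1$, then $gg'$ has infinite order.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varepsilon>0$ and let $(x_i)$ be a sequence such that
$$d(x_i,x_{i+2})\ge\max\{d(x_i,x_{i+1}),d(x_{i+1},x_{i+2})\}+2\delta+\varepsilon\quad\text{for all }i .$$
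By \eqref{hyp} and induction, $d(x_0,x_{i+1})\ge d(x_0,x_i)+\varepsilon$, so the sequence is unbounded. Applied to $x_i=g^ix$, this proves (i).

For (ii) put $P=(gx,g'x)_x$. By (i), $(gx,g^{-1}x)_x\ge\frac12d(x,gx)-\delta>P+\delta$, so $(g^{-1}x,g'x)_x\le P+\delta$. In the same way $(g'^{-1}x,gx)_x\le P+\delta$. The sequence $x,gx,gg'x,gg'gx,\dots$ then satisfies the above condition with $\varepsilon=1-4\delta$.
\end{proof}

\begin{thebibliography}{BCGS2}

\bibitem[AL]{AL} G.~Arzhantseva and I.~Lysenok, \emph{A lower bound on the growth of word hyperbolic groups}, J. London Math. Soc. 73 (2006).

\bibitem[BS]{BS} L.~Babai and E.~Szemer\'edi, \emph{On the complexity of matrix group problems I}, Proc. 25th FOCS (1984).

\bibitem[BL]{BL} A.~Bartels and W.~L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. 175 (2012).

\bibitem[BCGS1]{BCGS1} G.~Besson, G.~Courtois, S.~Gallot and A.~Sambusetti, \emph{Curvature-free Margulis lemma for Gromov-hyperbolic spaces}, arXiv:1712.08386.

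\bibitem[BCGS2]{BCGS2} G.~Besson, G.~Courtois, S.~Gallot and A.~Sambusetti, \emph{Finiteness theorems for Gromov-hyperbolic spaces and groups}, arXiv:2109.13025.

\bibitem[Be]{Be} M.~Bestvina, \emph{Degenerations of the hyperbolic space}, Duke Math. J. 56 (1988).

\bibitem[BGT]{BGT} E.~Breuillard, B.~Green and T.~Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BdH]{BdH} M.~Bucher and P.~de la Harpe, \emph{Free products with amalgamation and HNN-extensions of uniformly exponential growth}, Math. Notes 67 (2000).

\bibitem[BGLM]{BGLM} M.~Burger, T.~Gelander, A.~Lubotzky and S.~Mozes, \emph{Counting hyperbolic manifolds}, Geom. Funct. Anal. 12 (2002).

\bibitem[CS]{CS} F.~Cerocchi and A.~Sambusetti, \emph{Entropy and finiteness of groups with acylindrical splittings}, arXiv:1711.06210.

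\bibitem[Ch]{Ch} J.~Cheeger, \emph{Finiteness theorems for Riemannian manifolds}, Amer. J. Math. 92 (1970).

\bibitem[CDP]{CDP} M.~Coornaert, T.~Delzant and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[DS]{DS} T.~Delzant and M.~Steenbock, \emph{Product set growth in groups and hyperbolic geometry}, J. Topol. 13 (2020).

\bibitem[GH]{GH} \'E.~Ghys and P.~de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Progr. Math. 83, Birkh\"auser, 1990.

\bibitem[KS]{KS} I.~Kapovich and P.~Schupp, \emph{Random quotients of the modular group are rigid and essentially incompressible}, J. reine angew. Math. 628 (2009).

\bibitem[LS]{LS} X.~Legaspi and M.~Steenbock, \emph{Uniform growth in small cancellation groups}, arXiv:2405.14387.

\bibitem[LyS]{LyS} R.~Lyndon and P.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.

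\bibitem[Pa]{Pa} F.~Paulin, \emph{Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels}, Invent. Math. 94 (1988).

\bibitem[Pr]{Pr} S.~Pride, \emph{Some finitely presented groups of cohomological dimension two with property (FA)}, J. Pure Appl. Algebra 29 (1983).

\bibitem[Si]{Si} C.~Sims, \emph{Computational methods in the study of permutation groups}, in Computational Problems in Abstract Algebra, Pergamon, 1970.

\bibitem[Y]{Y} R.~Young, \emph{Counting hyperbolic manifolds with bounded diameter}, Geom. Dedicata 116 (2005); arXiv:math/0601560.

\end{thebibliography}

\end{document}
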